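\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Inverse Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ND}{\mathcal{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\bndry}{\partial\Omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Optimal depth-dependent stability]{Optimal depth-dependent stability in electrical impedance tomography}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Images in Electrical Impedance Tomography (EIT) are sharp near the surface of a body and blurred deep inside it. We determine the law behind this effect for the nonlinear inverse conductivity problem in every dimension $d\geq2$. For conductivities bounded in $C^s$, $s\geq 3d+2$, a data error $\eps$ leaves an uncertainty of exact order $\eps+\big(\rho/\log(2+\rho^s/\eps)\big)^s$ at a point of depth $\rho$. This formula contains both Lipschitz stability on the boundary and logarithmic stability in the interior. In a layer below the measurement area it remains valid for partial-boundary data. The proof inverts the domain so that its distant part, including the inaccessible boundary, becomes a small perturbation. Auxiliary results include a Carleman estimate with mixed exponential and polynomial weight, and complex geometrical optics solutions that decay away from the point of interest.
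\end{abstract}

\maketitle

\section{Introduction}

Electrical impedance tomography (EIT) forms an image of the conductivity inside a body from currents and voltages on its surface. The quality of such an image is far from uniform. A small anomaly just below the skin is easy to see, while the same anomaly in the middle of the chest may be lost in the noise. To interpret an image one therefore needs an error bound that depends on the depth.

In this work we find the optimal bound of this kind for the nonlinear problem, with no assumption on the shape or the sign of the anomaly.\smallskip

Let $\Omega\subset\R^d$, $d\geq 2$, be a smooth bounded domain. A current $\varphi$ with zero mean, applied on an open set $\Gamma\subset\bndry$, produces the potential $u$ given by
\begin{equation}\label{eq:cond}
\begin{array}{rl}
\nabla\cdot\sigma\nabla u\ =&0\quad\text{in }\Omega,\\
\sigma\partial_\nu u\ =&\varphi\quad\text{on }\Gamma,\\
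\sigma\partial_\nu u\ =&0\quad\text{on }\bndry\setminus\Gamma.
\end{array}
\end{equation}
The data are described by the Neumann-to-Dirichlet map (ND map) $\ND_\sigma:\varphi\mapsto u|_\Gamma$. We write $\rho(x)=\dist(x,\bndry)$ for the depth of a point. Let $\log\sigma_1$ and $\log\sigma_2$ be bounded in $C^s(\overline\Omega)$, $s\geq 3d+2$, and suppose that the two ND maps differ by at most $\eps$ in norm. Our main result, Theorem \ref{thm:main}, states for $\Gamma=\bndry$ that
\begin{equation}\label{eq:full}
|\sigma_1(x)-\sigma_2(x)|\leq C\left[\eps+\left(\frac{\rho(x)}{\log\big(2+\rho(x)^s/\eps\big)}\right)^{s}\right],\qquad x\in\overline\Omega.
\end{equation}
In Theorem \ref{thm:opt} we show that the right-hand side is attained, up to a constant, at every point and every noise level. If $\Gamma$ is an arbitrary open set, $\Gamma_0\subset\Gamma$ is compact and $0<\mu<1$, then we prove
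\begin{equation}\label{eq:partial}
|\sigma_1(x)-\sigma_2(x)|\leq C\left[\eps+\left(\frac{\rho(x)}{\log\big(2+\rho(x)^s/\eps\big)}\right)^{s}+\dist(x,\Gamma_0)^{(1+\mu)s}\right].
\end{equation}
For small $\eps$, the last term is dominated by the others at points below $\Gamma_0$ with depth at most $|\log\eps|^{-1/\mu}$. In this layer a small patch is as informative as the whole boundary.

Let us interpret \eqref{eq:full}. Stability is Lipschitz down to a depth of order $\eps^{1/s}$, and no further. Below that depth, the smallest visible detail has the size of the depth divided by the logarithm of the local signal-to-noise ratio $\rho^s/\eps$.

Stability results for general conductivities have concentrated on the two ends of this scale. On the boundary the conductivity depends on the data in a Lipschitz way, and its derivatives in a H\"older way \cite{SU88,Al90,AG09}. In the interior the modulus is logarithmic \cite{Al88}, with an exponent that grows with the smoothness \cite{No11,Sa13}, and the logarithm cannot be avoided \cite{Ma01}. Even with their best possible exponents, these two kinds of estimates give only the minimum of $\eps+\rho^s$ and $|\log\eps|^{-s}$. At depth $\rho=1/|\log\eps|$ this is $|\log\eps|^{-s}$, whereas the true order is $|\log\eps|^{-2s}$. Recent preprints announce uniqueness for smooth coefficients from a single boundary patch when $d\geq3$ \cite{OAI1}, and non-uniqueness for merely bounded conductivities when $d=3$ \cite{OAI2}. These concern exact data.

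The dependence on depth has been quantified in special situations. Nagayasu, Uhlmann and Wang \cite{NUW09} proved a depth-dependent stability estimate for a linearized inclusion problem in the plane. Alessandrini and Scapin \cite{AS17} obtained explicit formulas for the resolution of planar perturbations of a homogeneous conductivity that are concentrated near one point. Bounds on the distinguishability of inclusions are given in \cite{GK17,GH20}, and related considerations guide the design of reconstruction meshes in \cite{WR14}. We are not aware of an earlier estimate that joins the boundary and interior regimes for two general unknown conductivities.

For partial-boundary data we use an idea of Hauptmann, Santacesaria and Siltanen \cite{HSS17}. They regard a small missing piece of the boundary as a perturbation of the full-boundary problem, and then use complex geometrical optics (CGO) solutions only up to a cut-off frequency. We apply this idea after an inversion of the domain. The inversion magnifies the neighbourhood of a point at depth $\rho$ to unit size, and shrinks everything at unit distance, including $\bndry\setminus\Gamma$, to size $\rho$. In \cite{HSS17} the perturbation is measured in the data and is amplified exponentially in the cut-off frequency. We correct it in the exponentially weighted norms of the CGO solutions, where this amplification does not occur. None of the estimates of \cite{HSS17} is needed.

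Several other ingredients are borrowed. Conformal maps and inversions were used to study depth in \cite{Ide07,AS17,GK17,GH20}. CGO solutions go back to \cite{SU87}, and convexified weights and holomorphic amplitudes are used as in \cite{KSU07}. The planar case of Lemma \ref{lem:lin} follows Bukhgeim \cite{Bu08}. The final compactness argument is in the spirit of \cite{Si97}.

In Section \ref{sec:setting} we formulate the problem and invert the domain. In Section \ref{sec:perturb} we solve the equation in spaces of decaying functions and remove the inaccessible boundary. Section \ref{sec:CGO} contains the CGO solutions and the proof of \eqref{eq:full} and \eqref{eq:partial}. Optimality is proved in Section \ref{sec:opt}, and Section \ref{sec:concl} gives our conclusions.

\textit{Notation.} We write $a\lesssim b$ for $a\leq Cb$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Constants may depend on $\Omega,s,E,\Gamma,\Gamma_0,\mu$, introduced below, and on the exponents of polynomial weights. They never depend on the conductivities, the noise level, the scale $\delta$, the base point $x_0$ or the frequency. The dot product is bilinear.

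\section{Boundary measurements and inversion of the domain}\label{sec:setting}

Throughout, $\Omega$ is a bounded domain with smooth connected boundary and $s\geq3d+2$. By $C^s$ we mean $C^{k,\alpha}$, where $s=k+\alpha$ and $0<\alpha\leq1$. For a fixed $E>0$ we set
\[
\A=\{\sigma>0:\ \|\log\sigma\|_{C^s(\overline\Omega)}\leq E\}.
\]
We extend each $\log\sigma$ to $\R^d$, with uniformly bounded $C^s$ norm and support in a fixed ball.

We measure the data error by
\[
\|\ND_{\sigma_1}-\ND_{\sigma_2}\|_\Gamma=\sup\frac{|\langle\varphi_1,(\ND_{\sigma_1}-\ND_{\sigma_2})\varphi_2\rangle|}{\|\varphi_1\|_{H^{-1/2}(\bndry)}\|\varphi_2\|_{H^{-1/2}(\bndry)}},
\]
where $\varphi_1,\varphi_2\in L^2(\bndry)$ have zero mean and vanish outside $\Gamma$. For $\Gamma=\bndry$ this is the usual operator norm. A solution $u\in H^1(\Omega)$ of \eqref{eq:cond} with such a current, possibly complex, is called \emph{admissible}. Let $u_j$ be admissible for $\sigma_j$. Green's formula gives Alessandrini's identity
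\[
\int_\Omega(\sigma_1-\sigma_2)\nabla u_1\cdot\nabla u_2\,dx=\langle\varphi_1,(\ND_{\sigma_2}-\ND_{\sigma_1})\varphi_2\rangle .
\]
Hence $\|\ND_{\sigma_1}-\ND_{\sigma_2}\|_\Gamma\leq\eps$ implies
\begin{equation}\label{eq:aless}
\Big|\int_\Omega(\sigma_1-\sigma_2)\nabla u_1\cdot\nabla u_2\,dx\Big|\lesssim\eps\|\nabla u_1\|_{L^2(\Omega)}\|\nabla u_2\|_{L^2(\Omega)}.
\end{equation}

\begin{problem}
Given $x\in\overline\Omega$ and $0<\eps\leq1$, how large can $|\sigma_1(x)-\sigma_2(x)|$ be if $\sigma_1,\sigma_2\in\A$ and $\|\ND_{\sigma_1}-\ND_{\sigma_2}\|_\Gamma\leq\eps$?
\end{problem}

We treat two cases together.
\begin{itemize}
\item[\textbf{(F)}] Full-boundary data: $\Gamma=\bndry$.
\item[\textbf{(P)}] Partial-boundary data: $\Gamma\neq\bndry$, and we fix a nonempty compact set $\Gamma_0\subset\Gamma$ and $\mu\in(0,1)$. We put $\Sigma=\bndry\setminus\Gamma$ and $d_0=\frac12\dist(\Gamma_0,\Sigma)$.
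\end{itemize}

\subsection{The inverted domain}
Fix $\delta_0\in(0,1]$ such that $\Omega$ has interior and exterior tangent balls of radius $2\delta_0$ at every boundary point. Let $x_0\in\bndry$, let $\nu$ be the outer normal at $x_0$, and let $0<\delta\leq\delta_0$. We introduce the coordinates
\begin{equation}\label{eq:inv}
y=\delta\,\frac{x-p}{|x-p|^2},\qquad p=x_0+\delta\nu,\qquad\text{so that}\quad |y|=\frac{\delta}{|x-p|}.
\end{equation}
Let $G$ be the image of $\Omega$, and $G'$ the image of the larger set $\{\dist(x,\Omega)<\delta/2\}$. Since $\dist(p,\Omega)=\delta$, we have
\begin{equation}\label{eq:G1}
G\subset\{|y|\leq1\},\qquad G'\subset\{c\delta\leq|y|\leq2\},\qquad B(y,c|y|^2)\subset G'\ \text{ for }y\in G.
\end{equation}
For $0<t\leq\delta_0$ the ball $B(p+t\nu,t/2)$ has distance greater than $\delta/2$ from $\Omega$. Its image is $B(a\nu,a/2)$ with $a=4\delta/(3t)$. Therefore
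\begin{equation}\label{eq:G2}
B(a\nu,a/2)\cap G'=\emptyset\qquad\text{for all }a\geq2\delta/\delta_0 .
\end{equation}

\subsection{The inverted equation}
The map \eqref{eq:inv} is conformal. It turns the conductivity equation into $\nabla_y\cdot\gamma\nabla_yu=0$ with $\gamma=|y|^{4-2d}\sigma$. The function $\gamma^{1/2}$ is the Kelvin transform of $\sigma^{1/2}$. Thus $v=\gamma^{1/2}u$ satisfies $Pv=0$, where
\[
P=\Delta_y-V,\qquad V=\delta^2|y|^{-4}q,\qquad q=\sigma^{-1/2}\Delta_x\sigma^{1/2}.
\]
On the support of $\log\sigma$ we have $\delta/|y|=|x-p|\lesssim1$. So $V$ vanishes near $y=0$, and the chain rule gives
\begin{equation}\label{eq:V}
|V|\lesssim\delta^2|y|^{-4},\qquad|\partial^\alpha V|\lesssim|y|^{-2-|\alpha|}\quad\text{for }|\alpha|\leq3d.
\end{equation}
Moreover, $\gamma^{1/2}\nabla_y u=\D v$, where $\D=\nabla-\nabla\log\gamma^{1/2}$ and
\begin{equation}\label{eq:B}
|\nabla\log\gamma^{1/2}|\lesssim|y|^{-1},\qquad\nabla\log\gamma^{1/2}=(2-d)\frac{y}{|y|^2}+O(\delta|y|^{-2}).
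\end{equation}
We call $v$ admissible if $u$ is. For two conductivities we put
\[
F=\frac{\sigma_1-\sigma_2}{\sqrt{\sigma_1\sigma_2}}.
\]
After the change of variables a factor $\delta^{d-2}$ cancels from \eqref{eq:aless}, and we obtain for admissible $v_1,v_2$
\begin{equation}\label{eq:aless2}
\Big|\int_GF\,\D_1v_1\cdot\D_2v_2\,dy\Big|\lesssim\eps\|\D_1v_1\|_{L^2(G)}\|\D_2v_2\|_{L^2(G)}.
\end{equation}

\section{The distant part of the body as a perturbation}\label{sec:perturb}

The distant part of $\Omega$ now lies near $y=0$. The function $F$ may be much larger there than at the point of interest, so we need solutions that vanish to high order as $y\to0$. For $\ell\in\R^d$ with $K=|\ell|\geq1$, and $N\geq0$, we define
\[
\|v\|_{j,N}=\sum_{i=0}^jK^{-i}\big\||y|^{-N}e^{-\ell\cdot y}\nabla^iv\big\|_{L^2(G)},\qquad
\|h\|'_{N}=\big\||y|^{-N}e^{-\ell\cdot y}h\big\|_{L^2(G')}.
\]

\subsection{Solving the equation with decay}
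We begin with two estimates, for large and for moderate values of $R=|Y|$, where $Y=Ky$.

\begin{lemma}\label{lem:carl}
For $N\geq1$ there are $R_0,C>0$ such that for all unit vectors $e$ and all $w\in C_c^\infty(\{R>R_0\})$,
\[
\big\|R^{N-5/4}e^{e\cdot Y}w\big\|_{L^2}\leq C\big\|R^Ne^{e\cdot Y}\Delta w\big\|_{L^2}.
\]
\end{lemma}

\begin{proof}
We may take $w$ real. Let $\phi=e\cdot Y+N\log R+R^{-1/2}$ and $v=e^\phi w$. Then $e^\phi\Delta w=Sv+Av$, with $S=\Delta+|\nabla\phi|^2$ and $A=-2\nabla\phi\cdot\nabla-\Delta\phi$. Integration by parts gives
\[
\|Sv+Av\|^2=\|Sv\|^2+\|Av\|^2+4\int J-\int(\Delta^2\phi)v^2,
\]
where $J=\phi''(\nabla v,\nabla v)+\phi''(\nabla\phi,\nabla\phi)v^2$. With $\hat Y=Y/R$, the Hessian is $\phi''=\alpha I-\beta\,\hat Y\otimes\hat Y$, where
\[
\alpha=NR^{-2}-\tfrac12R^{-5/2},\qquad\beta=2NR^{-2}-\tfrac54R^{-5/2}>0,\qquad 2\alpha-\beta=\tfrac14R^{-5/2}.
\]
Put $t=e\cdot\hat Y$ and $U=(v^2+|\nabla v|^2)^{1/2}$. Since $\nabla\phi=e+O(R^{-1})$, we have
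\[
|e\cdot\nabla v|\lesssim|Av|+R^{-1}U,\qquad\phi''(\nabla\phi,\nabla\phi)=\alpha-\beta t^2+O(R^{-3}).
\]
Also $(\hat Y\cdot\nabla v)^2\leq(1-t^2)|\nabla v|^2+3|e\cdot\nabla v||\nabla v|$. Setting $a=\alpha-\beta(1-t^2)-\frac18R^{-5/2}$, we find
\[
J\geq a\,(|\nabla v|^2-v^2)+\tfrac18R^{-5/2}U^2-CR^{-2}|Av|U-CR^{-3}U^2.
\]
Here $a=O(R^{-2})$ and $\nabla a=O(R^{-3})$. Therefore
\begin{align*}
\Big|\int a(|\nabla v|^2-v^2)\Big|&=\Big|\int\big(-av\,Sv-v\nabla a\cdot\nabla v+a(|\nabla\phi|^2-1)v^2\big)\Big|\\
&\lesssim\int\big(R^{-2}|Sv|U+R^{-3}U^2\big).
\end{align*}
We use $CR^{-2}(|Sv|+|Av|)U\leq|Sv|^2+|Av|^2+C'R^{-4}U^2$ and $\Delta^2\phi=O(R^{-4})$. For large $R_0$ this leaves $\|Sv+Av\|^2\geq\frac14\int R^{-5/2}U^2$, which implies the claim.
\end{proof}

\begin{lemma}\label{lem:soft}
Let $b\geq4$ and $C_0,\eta>0$. Put $A=\{1\leq R<b\}$ and $A^*=\{b^{-1}<R<b^2\}$. There is $C_\eta$ such that
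\[
\|w\|_{L^2(A)}\leq\eta\|w\|_{L^2(A^*)}+C_\eta\|(\Delta-W)w\|_{L^2(A^*)}
\]
whenever $|W|\leq C_0$ and $w\in H^2(A^*)$ vanishes on $B(b^2\nu/2,b^2/4)$ for some unit vector $\nu$.
\end{lemma}

\begin{proof}
After a rotation $\nu$ is fixed. If the claim fails, there are $w_n,W_n$ with $\|w_n\|_{L^2(A^*)}=1$, $\|w_n\|_{L^2(A)}\geq\eta$ and $(\Delta-W_n)w_n\to0$ in $L^2(A^*)$. By interior regularity a subsequence converges in $L^2_{\rm loc}(A^*)$. The limit $w$ is nonzero, vanishes on a ball, and satisfies $|\Delta w|\leq C_0|w|$. As $A^*$ is connected, this contradicts unique continuation.
\end{proof}

In the following result it is essential that the power of $K$ does not depend on $N$.

\begin{proposition}\label{prop:solve}
For every $N\geq0$ there is a linear operator $\mathcal S$, depending on $N$ and $\ell$, such that for $h\in L^2(G')$
\[
P\mathcal Sh=h\ \text{ in }G',\qquad\|\mathcal Sh\|_{2,N}\lesssim K^{-3/4}\|h\|'_{N+4}.
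\]
\end{proposition}

\begin{proof}
Write $n=N+4$. We first show that
\begin{equation}\label{eq:dual}
\big\||y|^{n}e^{\ell\cdot y}w\big\|_{L^2}\lesssim K^{-3/4}\big\||y|^{n}e^{\ell\cdot y}Pw\big\|_{L^2},\qquad w\in C_c^\infty(G').
\end{equation}
In the variable $Y=Ky$ we have $P=K^2\widetilde P$, where $\widetilde P=\Delta_Y-W$ and $|W|\lesssim R^{-2}$ by \eqref{eq:V}. Let $e=\ell/K$ and $Z=\|R^ne^{e\cdot Y}\widetilde Pw\|_{L^2}$. Since $R^{5/4}|W|\lesssim R^{-3/4}$, Lemma \ref{lem:carl} holds with $\widetilde P$ in place of $\Delta$ after increasing $R_0$.

Let $A_j=\{b^j\leq R<b^{j+1}\}$ and $w_j=\|w\|_{L^2(A_j)}$. By \eqref{eq:G1} and \eqref{eq:G2} we can fix $b\geq 4$, depending only on $\Omega$, such that $w$ vanishes on $B(b^{j+2}\nu/2,b^{j+2}/4)$ whenever $w_j\neq0$. Rescaling Lemma \ref{lem:soft}, we get for all $j\in\mathbb Z$
\begin{equation}\label{eq:tri}
w_j\leq\eta(w_{j-1}+w_j+w_{j+1})+C_\eta b^{2j}\|\widetilde Pw\|_{L^2(A_{j-1}\cup A_j\cup A_{j+1})}.
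\end{equation}
Fix $j_0$ with $b^{j_0}>R_0$, and set
\[
I_{\rm in}=\Big(\sum_{j\leq j_0}b^{2j(n-2)}w_j^2\Big)^{1/2},\qquad
I_{\rm out}=\big\|R^{n-5/4}e^{e\cdot Y}w\big\|_{L^2(R\geq b^{j_0+1})}.
\]
Both are finite. The exponential weight is comparable to $1$ for $R\leq b^{j_0+2}$, so summing \eqref{eq:tri} gives
\[
I_{\rm in}\leq C\eta(I_{\rm in}+I_{\rm out})+C'_\eta Z.
\]
Next, multiply $w$ by a radial cut-off that rises from $0$ to $1$ in the interior of $A_{j_0}$, and apply Lemma \ref{lem:carl}. By Caccioppoli's inequality the commutator has norm at most $C(w_{j_0}+Z)$. Hence
\[
I_{\rm out}\leq C(Z+I_{\rm in}).
\]
The constants $C$ do not depend on $\eta$. Taking $\eta$ small we obtain $I_{\rm in}+I_{\rm out}\lesssim Z$, and so $\|R^{n-5/4}e^{e\cdot Y}w\|_{L^2}\lesssim Z$. Returning to $y$ and using $|y|\leq2$ proves \eqref{eq:dual}.

By \eqref{eq:dual}, the functional $Pw\mapsto\int hw$ is well defined and bounded in the weighted norm. Its Riesz representative in the closure of $PC_c^\infty(G')$ yields a function $v=\mathcal Sh$, linear in $h$, with $Pv=h$ in $G'$ and $\|v\|'_n\lesssim K^{-3/4}\|h\|'_n$.

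Finally, we apply interior $H^2$ estimates on balls of radius $c|y|^2/K$ centred at points $y\in G$. These balls lie in $G'$, and the weight is constant on each of them up to a bounded factor. Each derivative costs $K|y|^{-2}$. Summing over a cover with bounded overlap gives $\|v\|_{2,n-4}\lesssim\|v\|'_n+K^{-2}\|h\|'_n$.
\end{proof}

\subsection{Error analysis for the missing boundary}
In case (P) the inaccessible set $\Sigma$ is mapped into a ball of radius $O(\delta)$. We now show that it can be removed by a Neumann series.

\begin{proposition}[Admissible solutions]\label{prop:adm}
For every $N\geq0$ there are $n\geq N$ and $\delta_1>0$ with the following property. Let $v^0\in H^2(G')$ satisfy $\|v^0\|_{2,n}+\|Pv^0\|'_{n+4}\lesssim1$. In case {\rm(P)} assume also that
\begin{equation}\label{eq:Pcond}
\dist(x_0,\Sigma)\geq d_0,\qquad\delta\leq\delta_1,\qquad K\leq\delta^{-\mu}.
\end{equation}
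Then there is an admissible solution $v$ with
\[
\|v-v^0\|_{1,N}\lesssim K^{-3/4}\|Pv^0\|'_{n+4}+\delta K^{-d-1}.
\]
\end{proposition}

\begin{proof}
Let $v^1=v^0-\mathcal SPv^0$, where $\mathcal S$ is the operator of Proposition \ref{prop:solve} with exponent $n$. Then $Pv^1=0$ and $\|v^1\|_{2,n}\lesssim1$. In case (F) we take $n=N$ and $v=v^1$.

Consider case (P). On $G$ we have $|y|\gtrsim\delta$, and $K\leq\delta^{-1}$. So passing between the pairs $(x,u)$ and $(y,v)$ in unweighted Sobolev norms of order at most two costs only a fixed power of $\delta$. Below, $k_0$ is a large exponent that depends only on $d$.

For $v=\gamma^{1/2}u$ let $Tv=\sigma\partial_\nu u|_\Sigma$. On $\Omega\setminus B(x_0,d_0/2)$ we have $|y|\asymp\delta$ and $e^{\ell\cdot y}\asymp1$. The trace theorem therefore gives, for every $j$,
\begin{equation}\label{eq:T}
\|Tv\|_{L^2(\Sigma)}\lesssim\delta^{j-k_0}\|v\|_{2,j}.
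\end{equation}

Given $\varphi\in L^2(\Sigma)$, let $w$ be the solution of $\nabla\cdot\sigma\nabla w=0$ in $\Omega$ with zero mean whose current equals $\varphi$ on $\Sigma$ and is constant on $\Gamma$. Then $\|w\|_{H^1(\Omega)}\lesssim\|\varphi\|_{L^2(\Sigma)}$. Let $\chi$ be a cut-off at scale $\delta^{1-\mu}$, equal to $0$ for $|x-p|\leq\delta^{1-\mu}$ and to $1$ for $|x-p|\geq2\delta^{1-\mu}$. For small $\delta$ it equals $1$ near $\Sigma$. On its support $K|y|\leq1$.

The function $h=P(\gamma^{1/2}\chi w)$ on $G$, extended by zero to $G'$, is supported where $|y|\asymp\delta^\mu$. Hence
\[
\|h\|'_{j+4}\lesssim\delta^{-\mu j-k_0}\|\varphi\|_{L^2(\Sigma)}.
\]
Fix $j\geq N$ with $(1-\mu)j\geq2k_0+1$. Using $\mathcal S$ with exponent $j$, define
\[
\mathcal E\varphi=\gamma^{1/2}\chi w-\mathcal Sh.
\]
This is a solution in $G$, its current lies in $L^2(\bndry)$, and $\|\mathcal E\varphi\|_{1,N}\lesssim\delta^{-j-k_0}\|\varphi\|_{L^2(\Sigma)}$. By \eqref{eq:T},
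\[
\|T\mathcal E\varphi-\varphi\|_{L^2(\Sigma)}=\|T\mathcal Sh\|_{L^2(\Sigma)}\lesssim\delta^{(1-\mu)j-2k_0}\|\varphi\|_{L^2(\Sigma)}\leq\delta\|\varphi\|_{L^2(\Sigma)}.
\]
For small $\delta_1$ the operator $T\mathcal E$ thus has an inverse of norm at most $2$, and
\[
v=v^1-\mathcal E(T\mathcal E)^{-1}Tv^1
\]
is admissible. Again by \eqref{eq:T}, $\|v-v^1\|_{1,N}\lesssim\delta^{n-j-2k_0}$. The choice $n=j+2k_0+d+2$ makes this at most $C\delta^{d+2}\leq C\delta K^{-d-1}$.
\end{proof}

\section{CGO solutions and recovering the conductivity}\label{sec:CGO}

We recover $F$ in two parts. CGO solutions control its frequencies up to a cut-off determined by the noise, apart from a bounded set of low frequencies. These are handled by two injectivity lemmas.

From now on $N=\lceil s\rceil+1$, and $n$ is the corresponding exponent of Proposition \ref{prop:adm}. We fix an even integer $n_0$ such that the numbers $n_j=n_0-j(3d+3)$ satisfy $n_d\geq n+6$. In case (P) we assume the first two conditions of \eqref{eq:Pcond}.

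\subsection{CGO solutions with decay}
Let $\theta=e_1+ie_2$, with $e_1,e_2\in\R^d$ orthonormal, and put $z=\theta\cdot y$. Then $\theta\cdot\theta=0$ and $|z|\leq|y|$.

\begin{lemma}\label{lem:CGO}
Let $K\geq1$, with $K\leq\delta^{-\mu}$ in case {\rm(P)}. There is an admissible solution $v$ such that on $G$
\[
\D v=Ke^{Kz}\Big(\theta z^{n_0}+\sum_{j=1}^{d+1}K^{-j}A_j(y,\theta)+\varrho\Big),\qquad\big\||y|^{-s}\varrho\big\|_{L^2(G)}\lesssim K^{-d-3/4}.
\]
The functions $A_j$ do not depend on $K$. They and their derivatives in $\theta$ up to order $d+1$ are $O(|y|^{s})$.
\end{lemma}

\begin{proof}
The operator $\theta\cdot\nabla$ is a Cauchy--Riemann operator in the planes parallel to $e_1,e_2$. On compactly supported functions it is inverted by
\[
\mathcal Cg(y)=\frac1{2\pi}\int_{\R^2}\frac{g(y-t_1e_1-t_2e_2)}{t_1+it_2}\,dt.
\]
Choose $\chi\in C_c^\infty(B(0,3))$ equal to $1$ on $B(0,2)$. With $k=3d+3$, define $\phi_0=1$ and
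\[
\phi_{j+1}=-\tfrac12\,\mathcal C\Big[\chi\big(z^k\Delta\phi_j+2n_jz^{k-1}\theta\cdot\nabla\phi_j-z^kV\phi_j\big)\Big],\qquad0\leq j<d.
\]
By \eqref{eq:V}, the function $z^kV$ has bounded derivatives in $(y,\theta)$ up to order $3d$ on $B(0,3)$. The operator $\mathcal C$ preserves such bounds. By induction, $\phi_j$ has bounded derivatives in $(y,\theta)$ up to order $3d+2-2j\geq d+2$ for $1\leq j\leq d$.

Put $a_j=z^{n_j}\phi_j$. Since $\theta\cdot\nabla z=0$ and all powers of $z$ are harmonic, we have $\theta\cdot\nabla a_0=0$ and $2\theta\cdot\nabla a_{j+1}+Pa_j=0$ on $B(0,2)$. Hence
\[
v^0=e^{Kz}\sum_{j=0}^dK^{-j}a_j\qquad\text{satisfies}\qquad Pv^0=K^{-d}e^{Kz}Pa_d.
\]
With $\ell=Ke_1$ we get $\|v^0\|_{2,n}\lesssim1$ and $\|Pv^0\|'_{n+4}\lesssim K^{-d}$. Proposition \ref{prop:adm} provides an admissible $v$ with $\|v-v^0\|_{1,N}\lesssim K^{-d-3/4}$. The claim now follows from \eqref{eq:B}, with $A_j=\theta a_j+\D a_{j-1}$, where $a_{d+1}=0$, and $\varrho=K^{-1}e^{-Kz}\D(v-v^0)$.
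\end{proof}

Fix $\chi_0\in C_c^\infty(B(0,2))$ equal to $1$ on $B(0,1)$, and let $\beta(\xi)=\chi_0(\xi)-\chi_0(2\xi)$. We denote by $S_\lambda$ and $\Pi_\lambda$ the Fourier multipliers with symbols $\chi_0(\xi/\lambda)$ and $\beta(\xi/\lambda)$. We apply them to
\[
\Psi=|y|^{2n_0}F\,\mathbf 1_G.
\]

\begin{proposition}[Error in one frequency band]\label{prop:band}
Let $\sigma_1,\sigma_2\in\A$ and $\|\ND_{\sigma_1}-\ND_{\sigma_2}\|_\Gamma\leq\eps$. Suppose that $|F|\leq m|y|^{-2s}$ on $G$. Let $c_0\leq|y_1|\leq1$ and $\lambda\geq4$, with $\lambda\leq\delta^{-\mu}$ in case {\rm(P)}. Then, with constants that may depend on $c_0>0$,
\[
|\Pi_\lambda\Psi(y_1)|\lesssim m\lambda^{-3/4}+e^{C\lambda}\eps.
\]
\end{proposition}

\begin{proof}
For $\lambda/2\leq|\xi|\leq2\lambda$ write $\xi=2K\omega$ with $|\omega|=1$, so that $1\leq K\leq\lambda$. Let $\omega^\perp$ be a unit vector orthogonal to $\omega$. We apply Lemma \ref{lem:CGO} to $\sigma_1$ with $\theta_1=\omega^\perp-i\omega$, and to $\sigma_2$ with $\theta_2=-\omega^\perp-i\omega$. Then
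\[
K(\theta_1+\theta_2)=-i\xi,\qquad\theta_1\cdot\theta_2=-2,\qquad(\theta_1\cdot y)^{n_0}(\theta_2\cdot y)^{n_0}=|\theta_1\cdot y|^{2n_0}.
\]
We insert the two solutions in \eqref{eq:aless2} and divide by $-2K^2$. The terms containing a remainder $\varrho$ are estimated by the Cauchy--Schwarz inequality. This gives
\begin{equation}\label{eq:onexi}
\Big|\int_GFe^{-i\xi\cdot y}\Big(|\theta_1\cdot y|^{2n_0}+\sum_{j=1}^{2d+2}K^{-j}c_j\Big)dy\Big|\lesssim mK^{-d-3/4}+e^{CK}\eps,
\end{equation}
where the functions $c_j(y,\omega,\omega^\perp)$ and their derivatives in $(\omega,\omega^\perp)$ up to order $d+1$ are $O(|y|^{2s})$.

For each $\omega$ we can choose $\omega^\perp$ so that $y_1$ lies in the span of $\omega$ and $\omega^\perp$, and then $|\theta_1\cdot y_1|=|y_1|$. Hence the unit sphere has a finite partition of unity $(\pi_i)$ such that, near the support of each $\pi_i$, there is a smooth choice of $\omega^\perp$ with $|\theta_1\cdot y_1|\geq|y_1|/2$. By rotation invariance all bounds are uniform in $y_1$.

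We multiply the integral in \eqref{eq:onexi} by $\beta(\xi/\lambda)\pi_i(\omega)|\theta_1\cdot y_1|^{-2n_0}e^{i\xi\cdot y_1}$, integrate in $\xi$, and sum over $i$. The result is $O(m\lambda^{-3/4}+e^{C\lambda}\eps)$.

After $d+1$ integrations by parts in $\xi$, the terms containing $c_j$ contribute at most
\[
C\int_G|F|\,|y|^{2s}\lambda^{d-1}(1+\lambda|y-y_1|)^{-d-1}dy\lesssim m\lambda^{-1}.
\]
In the leading term we replace $|\theta_1\cdot y|^{2n_0}/|\theta_1\cdot y_1|^{2n_0}$ by $|y|^{2n_0}/|y_1|^{2n_0}$. The two quotients agree at $y=y_1$, and both are homogeneous of degree $2n_0$. So their difference and all its derivatives in $\omega$ are $O(|y|^{2s}|y-y_1|)$ on $G$. After $d+2$ integrations by parts, the replacement costs $O(m\lambda^{-1})$. What remains is $(2\pi)^d|y_1|^{-2n_0}\Pi_\lambda\Psi(y_1)$.
\end{proof}

\subsection{The low frequencies}
The first lemma concerns the limit $\delta\to0$, in which $\D$ becomes $\D_0=\nabla+(d-2)y/|y|^2$.

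\begin{lemma}\label{lem:poly}
Let $\Psi_\infty\in L^\infty(\R^d)$ have compact support. Suppose that
\[
\int\Psi_\infty|y|^{-2n_0}\,\D_0h_1\cdot\D_0h_2\,dy=0
\]
for all homogeneous harmonic polynomials $h_1,h_2$ of degree greater than $n_0$. Then $\Psi_\infty=0$.
\end{lemma}

\begin{proof}
Let $\mathcal H_l$ be the space of complex homogeneous harmonic polynomials of degree $l$, and fix $i>n_0$ and $l\geq0$. The span of the products $\mathcal H_{i+l}\cdot\mathcal H_i$ is an $O(d)$-invariant subspace of $\bigoplus_j|y|^{2j}\mathcal H_{2i+l-2j}$. The summands are irreducible and pairwise inequivalent. With $z=y\cdot(1,i,0,\dots,0)$, where this $i$ is the imaginary unit, the span contains $z^l|z|^{2i}$. On the unit sphere this function is not orthogonal to $z^l\in\mathcal H_l$. Hence the span contains $|y|^{2i}\mathcal H_l$.

For $h_1\in\mathcal H_{i+l}$ and $h_2\in\mathcal H_i$ we compute
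\[
\D_0h_1\cdot\D_0h_2=\tfrac12\Delta(h_1h_2)+(d-2)(2i+l+d-2)|y|^{-2}h_1h_2.
\]
The right-hand side is linear in $h_1h_2$. It maps $|y|^{2i}H$, $H\in\mathcal H_l$, to a positive multiple of $|y|^{2i-2}H$. So $\Psi_\infty$ is orthogonal to $|y|^{2(i-1-n_0)}\mathcal H_l$ for all $i>n_0$ and $l\geq0$. These spaces span all polynomials.
\end{proof}

The second lemma is the injectivity of the linearized problem at a smooth conductivity. Its proof uses standard arguments, which we include for completeness.

\begin{lemma}\label{lem:lin}
Let $\sigma\in\A$ and $g\in L^2(\Omega)$. If $\int_\Omega g\,\sigma\nabla u_1\cdot\nabla u_2\,dx=0$ for all solutions $u_1,u_2\in H^1(\Omega)$ of $\nabla\cdot\sigma\nabla u=0$, then $g=0$.
\end{lemma}

\begin{proof}
Extend $g$ by zero, and let $B$ be a ball containing $\overline\Omega$ and the support of $\log\sigma$. We recall the classical CGO solutions \cite{SU87,Ha96}. If $\zeta\cdot\zeta=0$ and $|\zeta|$ is large, there is a solution $u=\sigma^{-1/2}e^{\zeta\cdot x}(1+r)$ in $B$ with $\|r\|_{H^{d+3}(B)}\lesssim|\zeta|^{-1}$. The higher norm is available because the solution operator of \cite{Ha96} is a Fourier multiplier and $q\in W^{d+3,\infty}$.

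With $\zeta_{1,2}=\frac12(-i\xi\pm|\xi|\omega^\perp)$ and $|\xi|$ large we obtain
\[
\sigma\nabla u_1\cdot\nabla u_2=-\tfrac12|\xi|^2e^{-i\xi\cdot x}(1+r_\xi),\qquad\|r_\xi\|_{H^{d+2}(B)}\lesssim|\xi|^{-1}.
\]
The hypothesis and the Cauchy--Schwarz inequality then give
\[
|\hat g(\xi)|^2\lesssim|\xi|^{-2}\int(1+|\xi'|)^{-2d-4}|\hat g(\xi-\xi')|^2d\xi'.
\]
So $g\in H^t(\R^d)$ implies $g\in H^{t+1}(\R^d)$ for $t=0,1,2$. Hence $Q=\sigma^{-1}\nabla\cdot\sigma\nabla g$ belongs to $H^1(\R^d)$ and is supported in $\overline\Omega$. Since $2\sigma\nabla u_1\cdot\nabla u_2=\nabla\cdot\sigma\nabla(u_1u_2)$, we get
\[
\int Q\,v_1v_2\,dx=0\qquad\text{whenever }(\Delta-q)v_j=0\text{ in }B.
\]
It suffices to show that $Q=0$, because $g$ has compact support. If $d\geq3$, we fix $\xi$ and let $|\zeta_j|\to\infty$ with $\zeta_1+\zeta_2=-i\xi$. This gives $\hat Q(\xi)=0$.

Let $d=2$, write $z=x_1+ix_2$, and put $e_\tau=\exp(2i\tau\,\mathrm{Re}(z-z_0)^2)$ for $z_0\in B$. If $f$ is supported in a fixed ball, then
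\begin{equation}\label{eq:osc}
\Big|\int e_\tau f\,dx\Big|\lesssim\tau^{-5/6}\|f\|_{W^{1,3/2}}.
\end{equation}
To see this, use $W^{1,3/2}\subset L^6$ and a smooth cut-off at $|z-z_0|=\tau^{-1/2}$. Apply H\"older's inequality to the inner part, and integrate by parts once in the outer part.

Products of two $H^1$ functions lie locally in $W^{1,3/2}$. Thus \eqref{eq:osc} gives $\|e_\tau qa\|_{H^{-1}}\lesssim\tau^{-5/6}\|a\|_{H^1}$. Let $B'$ be a larger ball, and let $\chi\in C_c^\infty(B')$ equal $1$ on $B$. Denoting the Cauchy transforms by $\partial^{-1}$ and $\bar\partial^{-1}$, we see that
\[
\mathcal Ta=\tfrac14\bar\partial^{-1}\big(\chi\,\overline{e_\tau}\,\partial^{-1}(e_\tau qa)\big)
\]
has norm $O(\tau^{-5/6})$ on $H^1(B')$. Solving $r_1=\mathcal T(1+r_1)$ gives a solution $v_1=e^{i\tau(z-z_0)^2}(1+r_1)$ in $B$ with $\|r_1\|_{H^1}\lesssim\tau^{-5/6}$. Exchanging $\partial$ and $\bar\partial$ gives $v_2=e^{i\tau(\bar z-\bar z_0)^2}(1+r_2)$ with the same bound. By \eqref{eq:osc} and the embedding $H^1\subset L^4$,
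\[
\int e_\tau Q\,dx=-\int e_\tau Q\,(r_1+r_2+r_1r_2)\,dx=O(\tau^{-5/3}),
\]
uniformly in $z_0\in B$. On the other hand, by Plancherel's theorem $\frac{2\tau}\pi\int e_\tau Q\,dx$ converges to $Q(z_0)$ in $L^2(dz_0)$ as $\tau\to\infty$. Hence $Q=0$.
\end{proof}

\subsection{Depth-dependent reconstruction error}
For $0<\eps\leq1$ we define the \emph{resolution length}
\[
r(x)=\eps^{1/s}+\psi(\rho(x)),\qquad\psi(t)=\frac{t}{\log(e+t\eps^{-1/s})},
\]
in case (F). In case (P) we add the term $\dist(x,\Gamma_0)^{1+\mu}$. Then $r(x)^s$ is comparable to the bracket in \eqref{eq:full} or \eqref{eq:partial}, respectively. Note that $0\leq\psi'\leq1$, and that $\psi(at)\leq a\psi(t)$ for $a\geq1$.

\begin{theorem}[Depth-dependent stability]\label{thm:main}
Let $d\geq2$ and $s\geq3d+2$. In each of the cases {\rm(F)} and {\rm(P)} there is a constant $C$ such that, for all $0<\eps\leq1$ and all $\sigma_1,\sigma_2\in\A$ with $\|\ND_{\sigma_1}-\ND_{\sigma_2}\|_\Gamma\leq\eps$,
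\[
|\sigma_1(x)-\sigma_2(x)|\leq C\,r(x)^s,\qquad x\in\overline\Omega.
\]
\end{theorem}

\begin{proof}
Suppose not. Then there is a sequence of triples $(\sigma_1,\sigma_2,\eps)$ as in the statement along which
\[
M=\max_{\overline\Omega}|F|/r^s\to\infty.
\]
We omit the index of the sequence and pass to subsequences freely.

\emph{Step 1: choice of the scale.} Let the maximum be attained at $x_*$, and put $\rho_*=\rho(x_*)$, $r_*=r(x_*)$ and $m=|F(x_*)|=Mr_*^s$. Since $F$ is uniformly bounded,
\begin{equation}\label{eq:small}
r_*\to0,\qquad\eps/m\leq r_*^s/m=1/M\to0.
\end{equation}
Fix $\kappa\in(0,1]$, depending only on $\Omega$, with $\kappa\max(\rho,r)\leq\delta_0$ on $\overline\Omega$. Set
\[
\delta=\kappa\max(\rho_*,r_*),\qquad\tau=\max(\rho_*,r_*)/r_*\geq1.
\]
Let $x_0$ be a boundary point nearest to $x_*$, and use the coordinates \eqref{eq:inv}. Then $|x_*-p|\lesssim\delta$, so the image $y_*$ of $x_*$ satisfies $|y_*|\geq c_0>0$. In case (P) we have $\dist(x_*,\Gamma_0)\to0$. Thus $\delta\to0$, and the first two conditions of \eqref{eq:Pcond} eventually hold.

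For $x\in\Omega$, both $\rho(x)$ and $|x-x_*|$ are $O(|x-p|)=O(\delta/|y|)$. As $\psi(\delta)\leq r_*$, it follows that $\psi(\rho(x))\lesssim r_*/|y|$. In case (P) we also have $\delta^{1+\mu}\lesssim r_*$, and hence $\dist(x,\Gamma_0)^{1+\mu}\lesssim r_*|y|^{-2}$. In both cases $r(x)\lesssim r_*|y|^{-2}$. By the maximality of $M$,
\begin{equation}\label{eq:growth}
|F|\lesssim m|y|^{-2s}\quad\text{on }G.
\end{equation}
So $\Psi/m$ is bounded, and we may assume that it converges weak-$*$ in $L^\infty(\R^d)$ to a function $\Psi_\infty$ supported in the closed unit ball. We will show that $\Psi_\infty$ is both nonzero and zero.

\emph{Step 2: $\Psi_\infty\neq0$.} Choose a closed ball of radius $\delta$ in $\overline\Omega$ that contains $x_*$, centred at $x_*$ if $\tau>1$. In the variable $X=(x-p)/\delta$ it is a unit ball contained in $\{1\leq|X|\leq C\}$. There the top-order $C^s$ seminorm of $F$ is $O(\delta^s)$, and $|F|\lesssim m$ by \eqref{eq:growth}. By interpolation,
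\begin{equation}\label{eq:Cs}
\|F\|_{C^s}\lesssim m+\delta^s\quad\text{on this ball, in the variable }X.
\end{equation}

Suppose first that $\tau$ is bounded. Then $\delta^s\lesssim r_*^s=m/M$, so $F/m$ is uniformly Lipschitz on the ball. Hence $\Psi/m$ has one sign and is bounded away from zero on some ball of fixed radius in the variable $y$. This gives $\Psi_\infty\neq0$.

Suppose next that $\tau\to\infty$. Then $\tau=\rho_*/r_*\leq L$, where $L=\log(e+\rho_*\eps^{-1/s})$. Moreover
\[
r_*\eps^{-1/s}\geq1+\frac{e^L-e}{L}\gtrsim e^{L/2},\qquad\text{and therefore}\qquad\eps\lesssim e^{-\tau}r_*^s.
\]
In case (P) we also have $\tau\leq\rho_*^{-\mu}\leq\delta^{-\mu}$. Let $\lambda_1$ be the largest power of $2$ not exceeding $c_1\tau$, where $c_1\in(0,1)$ is a small constant. Let $\lambda_0\geq4$ be a fixed power of $2$. We sum Proposition \ref{prop:band} at the point $y_*$ over the dyadic $\lambda$ with $\lambda_0<\lambda\leq\lambda_1$. For small $c_1$ this gives
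\[
|S_{\lambda_1}\Psi(y_*)-S_{\lambda_0}\Psi(y_*)|\lesssim m\lambda_0^{-3/4}+e^{C\lambda_1}\eps\lesssim m\lambda_0^{-3/4}+r_*^s.
\]
By \eqref{eq:Cs}, the $C^s$ norm of $\Psi$ on a ball of fixed radius around $y_*$ is $O(m+\delta^s)$, and $|\Psi|\lesssim m$ everywhere. The kernel of $S_1$ is a Schwartz function with integral one whose higher moments all vanish. Taylor's formula therefore yields
\[
|\Psi(y_*)-S_{\lambda_1}\Psi(y_*)|\lesssim\lambda_1^{-s}(m+\delta^s)\lesssim m\tau^{-s}+r_*^s.
\]
Now $|\Psi(y_*)|\geq c_0^{2n_0}m$ and $r_*^s=m/M$. If $\lambda_0$ is fixed large enough, we conclude that eventually $|S_{\lambda_0}\Psi(y_*)|\geq\frac12c_0^{2n_0}m$. Along a subsequence $y_*$ converges. Thus $S_{\lambda_0}\Psi_\infty$ is nonzero at the limit point, and again $\Psi_\infty\neq0$.

\emph{Step 3: $\Psi_\infty=0$.} Suppose first that $\delta\to0$. Let $h_1,h_2$ be homogeneous harmonic polynomials of degree greater than $n_0$, and let $\ell$ be any unit vector. By \eqref{eq:V},
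\[
\|P_jh_j\|'_{n+4}=\|V_jh_j\|'_{n+4}\lesssim\delta^2.
\]
Proposition \ref{prop:adm} gives admissible solutions $v_j$ with $\|v_j-h_j\|_{1,N}\to0$. By \eqref{eq:B} it follows that
\[
\big\||y|^{-s}(\D_jv_j-\D_0h_j)\big\|_{L^2(G)}\to0.
\]
We divide \eqref{eq:aless2} by $m$ and pass to the limit, using \eqref{eq:small} and \eqref{eq:growth}. The result is the hypothesis of Lemma \ref{lem:poly}. Hence $\Psi_\infty=0$.

Suppose finally that $\delta$ tends to a positive limit, so that we are in case (F). We may assume that $x_0$ converges. Then the maps \eqref{eq:inv} converge smoothly on $\overline\Omega$, and $F/m$ converges weak-$*$ in $L^\infty(\Omega)$ to a function $g$ that vanishes only if $\Psi_\infty$ does. We may also assume that $\sigma_j$ converges uniformly to some $\sigma_j^\infty\in\A$.

Since $\eps\to0$, the two limits have the same ND map. The full-boundary ND map determines a $C^2(\overline\Omega)$ conductivity, by \cite{SU87,Na88} for $d\geq3$ and by \cite{Na96} for $d=2$. So $\sigma_1^\infty=\sigma_2^\infty=:\sigma$. For a fixed current, the solutions for $\sigma_j$ converge in $H^1(\Omega)$ to the solution for $\sigma$. Dividing \eqref{eq:aless} by $m$, we obtain in the limit
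\[
\int_\Omega g\,\sigma\nabla u_1\cdot\nabla u_2\,dx=0.
\]
This holds for currents in $L^2(\bndry)$, and by density for all $H^1$ solutions. Lemma \ref{lem:lin} gives $g=0$, and hence $\Psi_\infty=0$. This contradicts Step 2.
\end{proof}

The estimate extends at once to derivatives.

\begin{corollary}
Under the assumptions of Theorem \ref{thm:main}, for $|\alpha|<s$,
\[
|\partial^\alpha(\sigma_1-\sigma_2)(x)|\lesssim r(x)^{s-|\alpha|},\qquad x\in\overline\Omega.
\]
\end{corollary}

\begin{proof}
The function $r$ is uniformly Lipschitz. So $x$ lies in a closed ball in $\overline\Omega$ of radius $cr(x)$ on which $r\asymp r(x)$. On this ball, interpolate between Theorem \ref{thm:main} and the $C^s$ bound.
\end{proof}

\section{Optimality results}\label{sec:opt}

We now show that \eqref{eq:full} cannot be improved at any point. The construction combines the exponential decay of high harmonics, as in \cite{Ma01}, with the Borsuk--Ulam theorem, whose use for lower bounds is familiar from nonlinear approximation \cite{DHM89}.

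\begin{theorem}[Optimality]\label{thm:opt}
There is $c>0$ such that for every $x\in\overline\Omega$ and $0<\eps\leq1$ there are $\sigma_1,\sigma_2\in\A$ with $\|\ND_{\sigma_1}-\ND_{\sigma_2}\|_{\bndry}\leq\eps$ and
\[
|\sigma_1(x)-\sigma_2(x)|\geq c\left[\eps+\left(\frac{\rho(x)}{\log\big(2+\rho(x)^s/\eps\big)}\right)^{s}\right].
\]
\end{theorem}

\begin{proof}
It suffices to attain each of the two terms separately. The first is attained by the constants $\sigma_1=1$ and $\sigma_2=e^{a\eps}$, with $a>0$ small.

For the second, let $\rho=\rho(x)>0$ and $k=\lceil\log(2+\rho^s/\eps)\rceil$. Let $B$ be a ball of radius $\rho/2$, whose position we choose later. Divide the shell between the radii $\rho/8$ and $\rho/4$ into $k+1$ shells of equal width. Let $\beta_1,\dots,\beta_{k+1}$ be radial bump functions supported in these shells, obtained by rescaling one smooth profile with maximum $1$. For $t\in[-1,1]^{k+1}$ define
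\[
\sigma_t=\exp\Big(a(\rho/k)^s\sum_it_i\beta_i\Big).
\]
If $a>0$ is small, independently of $\rho$ and $k$, then $\|\log\sigma_t\|_{C^s}\leq E$.

The Dirichlet-to-Neumann map $\Lambda_t$ of $\sigma_t$ in $B$ acts on spherical harmonics of degree $j$ as multiplication by a number $\lambda_j(t)$. This number is continuous in $t$, and $\lambda_0(t)=0$. By the Borsuk--Ulam theorem there is a point $t$ on the boundary of the cube with
\[
\lambda_j(t)=\lambda_j(-t),\qquad1\leq j\leq k.
\]
For $j>k$ we use the standard inequalities
\[
\int_B\frac{\sigma_t-1}{\sigma_t}|\nabla h|^2\leq\langle(\Lambda_t-\Lambda_0)h,h\rangle\leq\int_B(\sigma_t-1)|\nabla h|^2,
\]
which hold for harmonic $h$ by Dirichlet's principle. A homogeneous harmonic polynomial of degree $j$ has at most the fraction $4^{-j}$ of its energy in the ball of half the radius. Hence
\[
|\lambda_j(\pm t)-\lambda_j(0)|\lesssim a(\rho/k)^s4^{-j}\lambda_j(0).
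\]

Some $t_i$ equals $\pm1$, so $|\sigma_t-\sigma_{-t}|\gtrsim a(\rho/k)^s$ at a point within $\rho/4$ of the centre of $B$. We position $B$ so that this point is $x$. Then $B\subset\Omega$. If $u_\pm$ are solutions in $\Omega$ for $\sigma_{\pm t}$, then
\begin{align*}
\Big|\int_\Omega(\sigma_t-\sigma_{-t})\nabla u_+\cdot\nabla u_-\,dx\Big|&=|\langle(\Lambda_t-\Lambda_{-t})u_+,u_-\rangle_{\partial B}|\\
&\lesssim a\rho^s4^{-k}\|\nabla u_+\|_{L^2(\Omega)}\|\nabla u_-\|_{L^2(\Omega)}.
\end{align*}
Since $\rho^s4^{-k}\leq\eps$, Alessandrini's identity shows that $\|\ND_{\sigma_t}-\ND_{\sigma_{-t}}\|_{\bndry}\leq\eps$ for small $a$.
\end{proof}

Restricting the measurements to $\Gamma$ can only decrease the data error. So the first two terms of \eqref{eq:partial} are optimal as well.

\section{Conclusions}\label{sec:concl}

We have determined how the stability of the nonlinear inverse conductivity problem depends on depth. With full-boundary data of accuracy $\eps$, any conductivity in $\A$ that fits the data is correct up to $Cr(x)^s$ at every point $x$. By Theorem \ref{thm:opt}, no reconstruction method has a smaller worst-case error at any point, apart from the constant.

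The main step was to view the distant part of the body as a small perturbation after an inversion. The same step removes the inaccessible boundary, so that partial-boundary data reach the optimal accuracy in a layer below the measurement area.

Three questions remain. The threshold $s\geq3d+2$ comes from the expansion in Lemma \ref{lem:CGO} and is unlikely to be sharp. The constant in Theorem \ref{thm:main} is obtained by compactness and is not explicit. Finally, we do not claim that the last term of \eqref{eq:partial} is necessary, and the optimal law for partial-boundary data at greater depth is not settled here.

\end{document}
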